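\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\SO{\mathrm{SO}(3)}
\newcommand\calH{\mathcal{H}}
\newcommand\calC{\mathcal{C}}
\newcommand\calN{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large Sharp-interface limit for the cubic-to-tetragonal\\[1mm]
phase transition in dimension three}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We determine the $\Gamma$-limit of the frame-indifferent, singularly perturbed elastic energy for the three martensitic variants of a cubic-to-tetragonal transformation in $\R^3$. The limit is finite only on laminates, where it is a weighted area of the twin boundaries. The proof rests on a construction which connects any deformation of small energy to a stress-free affine one. The deformation is averaged on layers that refine towards a suitably chosen plane, and the resulting strain is realized by new laminates.
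\end{minipage}
\end{center}

\section{Introduction}

In the nonlinear theory of martensitic transformations \cite{BallJames} the stored energy of a crystal vanishes on several copies of $\SO$, one for each variant. The standard three-dimensional example is the cubic-to-tetragonal transformation. Its wells are
\[
K:=\bigcup_{j=1}^3\SO U_j,\qquad U_j:=\beta\,\Id+(\alpha-\beta)\,e_j\otimes e_j,
\]
with $\alpha,\beta>0$ and $\alpha\ne\beta$. Let $W:\R^{3\times3}\to[0,\infty)$ be a Borel function such that, for some $c_W\geq1$, all $F$ and all $Q\in\SO$,
\begin{equation}\label{e:W}
W(QF)=W(F),\qquad c_W^{-1}\dist^2(F,K)\le W(F)\le c_W\dist^2(F,K).
\end{equation}
Interfacial energy is accounted for by the functional
\[
E_\eps(u,\Omega):=\int_\Omega\Big(\frac1\eps W(\nabla u)+\eps|\nabla^2u|^2\Big)dx,
\qquad u\in H^2(\Omega;\R^3),
\]
extended by $+\infty$ to the rest of $L^1(\Omega;\R^3)$. We are interested in its limit as $\eps\to0$.

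For gradient fields the first result of this type is due to Conti, Fonseca and Leoni \cite{CFL}, who considered two wells without frame indifference. Conti and Schweizer treated two frame-indifferent wells in the plane, both in the geometrically linear \cite{CSlin} and in the nonlinear theory \cite{CS}. Davoli and Friedrich \cite{DF,DF2} reached higher dimension for two wells with a single rank-one connection, after adding to the energy a strong anisotropic penalization of second derivatives. For wells depending on the position we refer to \cite{DDFS}.

For the three tetragonal wells the available results concern rigidity. Kirchheim \cite{Kirchheim} proved that stress-free deformations with gradient in $BV$ are locally laminates, extending the two-well theorem of Dolzmann and M\"uller \cite{DM}. Quantitative estimates close to one variant were obtained in \cite{ChermisiConti,JL}, and the geometrically linear theory was studied in \cite{CapellaOtto,Simon}. To our knowledge, the sharp-interface limit for these wells has remained open. We identify it here, with no additional penalization and no restriction on $\alpha$ and $\beta$.

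Let $\calN$ be the set of the six twin normals $(e_i\pm e_j)/\sqrt2$, $i<j$. For each $\nu=(e_i\pm e_j)/\sqrt2$ there is a unique vector $a_\nu$ with $U_i+a_\nu\otimes\nu\in\SO U_j$. We set $u_\nu(x):=U_ix+a_\nu(x\cdot\nu)_+$, fix an open unit cube $Q_\nu$ centered at the origin with two faces orthogonal to $\nu$, and define
\begin{equation}\label{e:k}
k(\pm\nu):=\inf\Big\{\liminf_{i\to\infty}E_{\eps_i}(u_i,Q_\nu):\ \eps_i\to0,\ u_i\to u_\nu\text{ in }L^1(Q_\nu;\R^3)\Big\}.
\end{equation}
The limiting energy is
\[
E_0(u,\Omega):=\int_{J_{\nabla u}\cap\Omega}k(\nu_{\nabla u})\,d\calH^2\qquad\text{if }\nabla u\in BV(\Omega;K),
\]
and $+\infty$ otherwise. As in \cite{CS,DF} we work on strictly star-shaped sets. Up to a translation, this means that $\overline\Omega\subset\rho\,\Omega$ for all $\rho>1$.

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^3$ be a bounded, strictly star-shaped Lipschitz set and let $W$ obey \eqref{e:W}. Then $0<k(\nu)<\infty$ for all $\nu\in\calN$, and the following holds.
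\begin{enumerate}
\item If $\eps_i\to0$ and $\sup_iE_{\eps_i}(u_i,\Omega)<\infty$, then, up to a subsequence and to additive constants, $u_i$ converges in $H^1(\Omega;\R^3)$ to some $u$ with $\nabla u\in BV(\Omega;K)$.
\item As $\eps\to0$, the functionals $E_\eps(\cdot,\Omega)$ $\Gamma$-converge to $E_0(\cdot,\Omega)$ in $L^1(\Omega;\R^3)$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{s:gamma} and follows the scheme of \cite{CS}. The difficulty lies in the upper bound. In order to join the optimal profiles of several interfaces one has to make each of them affine away from its interface. There the energy is small, but this does not rule out plates of the other two variants with thickness of order $\eps^{1/2}$. In the plane such inclusions are avoided by a suitable line. In space they can form ribbons which cross every separating surface. Ending a ribbon by an elastic interpolation creates a dislocation, and the energy grows by a factor $|\log\eps|$. The following result removes this obstruction. For $\nu\in S^2$ and $R>0$ we write
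\[
\Sigma_R:=\{x\in\R^3:\ 0<x\cdot\nu<1,\ |x-(x\cdot\nu)\nu|<R\}.
\]

\begin{theorem}\label{t:cut}
For every $\nu\in S^2$ and $R>0$ there are $R'>R$ and $\eta_0,c>0$ with the following property. If $0<\eps\le\eta\le\eta_0$ and $E_\eps(u,\Sigma_{R'})\le\eta$, then there is $v\in H^2(\Sigma_R;\R^3)$ such that
\begin{enumerate}
\item $v=u$ on $\{x\cdot\nu<1/8\}$;
\item $v$ is affine on $\{x\cdot\nu>3/4\}$, with gradient in $K$;
\item $E_\eps(v,\Sigma_R)\le c\,\eta^{1/3}$.
\end{enumerate}
\end{theorem}

Our starting point is the approximation of $SBD^p$ functions by Conti, Focardi and Iurlano \cite[Theorem 2.1]{CFI}, which builds on \cite{CSlin,CS}. They select by averaging a circle near which the defects are sparse on all dyadic scales. They then rebuild the function on layers which refine towards that circle, so that the trace is preserved and the defects disappear. We do the same with a plane, and with inclusions in place of cracks.

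Two changes compensate for the fact that the inclusions cannot be avoided. First, the resolution in each layer is much finer than the distance from the plane. This makes the mismatch between consecutive layers summable, at the price of a large strain. Second, this strain is not paid for elastically. We show in Section~\ref{s:reg} that it lies, up to a summable error, in the convex cone generated by four twinning shears. In Section~\ref{s:approx} we fill the cells of each layer with laminates which realize it. As in branching constructions \cite{KohnMuller}, the total area of the new interfaces is small, although they accumulate at the plane.

We write $e(w):=\sym\nabla w$ and $b\odot n:=\sym(b\otimes n)$. We fix a smooth radial probability density $\kappa$ supported in the unit ball, and set $\kappa_h:=h^{-3}\kappa(\cdot/h)$, $w_h:=w*\kappa_h$ and $[g]_h(x):=\fint_{B_h(x)}g$. Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $\alpha,\beta,c_W$ and on the domains, but never on $\eps,\eta,\delta,h$.

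\section{Regularity of deformations close to one variant}\label{s:reg}

In this section the first variant is taken as reference configuration. With $\lambda:=\alpha/\beta\ne1$ the wells become $\tilde K:=\bigcup_j\SO V_j$, where
\[
V_1:=\Id,\qquad V_2:=\diag(\lambda^{-1},\lambda,1),\qquad V_3:=\diag(\lambda^{-1},1,\lambda).
\]
The unit vectors $d_\pm:=(\lambda,\pm1,0)/\sqrt{1+\lambda^2}$ satisfy $|V_2d_\pm|=1$. Hence there are rotations $R_\pm$ about $e_3$ with $R_\pm V_2d_\pm=d_\pm$, and
\begin{equation}\label{e:twins}
R_\pm V_2=\Id+b_\pm\otimes n_\pm .
\end{equation}
Here $n_\pm$ is a unit vector orthogonal to $d_\pm$ and $e_3$. The vector $b_\pm\neq0$ is orthogonal to $e_3$ and, since $\det V_2=1$, to $n_\pm$. Exchanging the second and third coordinates gives two analogous matrices in $\SO V_3$. We denote these four matrices by $\Id+b_j\otimes n_j$ and set
\[
\calC:=\Big\{\sum_{j=1}^4c_j\,b_j\odot n_j:\ c_j\ge0\Big\}.
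\]
Given $\nu\in S^2$ and $R>0$, we use the nested cylinders
\[
P_j:=\Big\{x:\ \tfrac j{100}<x\cdot\nu<1-\tfrac j{100},\ |x-(x\cdot\nu)\nu|<R+1-\tfrac j{100}\Big\},\quad j=0,\dots,7,
\]
and we fix $h_*:=10^{-3}$.

\begin{theorem}\label{t:strain}
Let $L\geq1$ and $0<\delta\le h\le h_*$. Let $w:P_1\to\R^3$ be $L$-Lipschitz, set $f:=\dist(\Id+\nabla w,\tilde K)$, and assume that
\begin{equation}\label{e:hyp}
\|f\|_{L^2(P_1)}+\|w\|_{L^1(P_1)}+\|\nabla w\|^2_{L^2(P_1)}\le L\delta .
\end{equation}
Define $m:=|\nabla w|^2+f$ and, denoting by $\bar w$ the mean of $w$ on $B_{4h}(x)$,
\[
A_h(x):=[m]_{4h}(x)+\frac1h\Big(\fint_{B_{4h}(x)}|w-\bar w|^{3/2}dy\Big)^{2/3}.
\]
Then, with constants which depend also on $L$,
\begin{enumerate}
\item $|e(w)|\lesssim m$ a.e., $\|m\|_{L^1(P_1)}\lesssim\delta$ and $\|w\|_{L^6(P_2)}\lesssim\delta$;
\item $\displaystyle\int_{P_4}A_h^p\,dx\lesssim\delta^ph^{1-p}$ for $2\le p\le4$;
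\item $\displaystyle\int_{P_5}\dist^2(e(w_h),\calC)\,dx\lesssim\frac{\delta^2}h\max\{h,\delta/h\}^{1/3}$.
\end{enumerate}
\end{theorem}

A single plate of thickness $\delta$ shows that (ii) is sharp. The point is the additional small factor in (iii).

\begin{proof}
Let $u(x):=x+w(x)$. At each point we choose a well which is closest to $\nabla u$. For $j=2,3$ we let $\chi_j$ be the characteristic function of the set where this is $\SO V_j$. Clearly $\chi_j\lesssim|\nabla w|^2$. With $X_j:=\frac12(V_j^2-\Id)$ we have $\nabla u^T\nabla u=\Id+2\sum_j\chi_jX_j+O(f)$, that is,
\begin{equation}\label{e:strain}
e(w)=\chi_2X_2+\chi_3X_3-\tfrac12\nabla w^T\nabla w+O(f).
\end{equation}
This gives $|e(w)|\lesssim m$. The bound on $\|m\|_{L^1}$ is immediate from \eqref{e:hyp}.

\medskip
\emph{Step 1. Directions which are shortened.} As in \cite{CS,JL} we consider
\[
\mathcal D:=\{d\in S^2:\ |V_2d|<1,\ |V_3d|<1\}.
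\]
This set is open and symmetric. It contains $e_1$ if $\lambda>1$, and $(e_2+e_3)/\sqrt2$ if $\lambda<1$. By \eqref{e:strain},
\begin{equation}\label{e:short}
d\cdot\nabla w\,d+\tfrac12|\nabla w\,d|^2\le cf\qquad\text{for all }d\in\mathcal D.
\end{equation}
We sum over three linearly independent $d_1,d_2,d_3\in\mathcal D$ and integrate by parts. For every Lipschitz $\psi\ge0$ with compact support in $P_1$ this yields
\begin{equation}\label{e:dual}
\int m\,\psi\,dx\lesssim\int\big(f\psi+|w||\nabla\psi|\big)dx .
\end{equation}

Define $\Phi(x):=\delta+\int_{P_1}f(y)|x-y|^{-2}dy$. This function is bounded, and the standard properties of Riesz potentials give
\begin{equation}\label{e:Phi}
\|\Phi\|_{L^6(P_0)}+\|\nabla\Phi\|_{L^2(\R^3)}\lesssim\delta,\qquad
[\Phi]_r+r[f\chi_{P_1}]_r\lesssim\Phi\quad\text{for all }r>0.
\end{equation}
Let $x\in P_2$ and $r_0:=1/100$. For almost every $d\in\mathcal D$ and all $r<r_0$, \eqref{e:short} implies
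\[
-w(x)\cdot d\le|w(x+rd)|+c\int_0^{r_0}f(x+td)\,dt .
\]
We integrate over $r\in(r_0/2,r_0)$ and over $d$ in a small spherical cap centered at $\pm d_k$. Recalling \eqref{e:hyp} we obtain $|w(x)\cdot d_k|\lesssim\Phi(x)$ for $k=1,2,3$. Therefore $|w|\lesssim\Phi$ in $P_2$, and (i) is proved.

\medskip
\emph{Step 2. Proof of (ii).} Let $r\le4h_*$ and $x\in P_4$. We apply \eqref{e:dual} with a cutoff function between $B_r(x)$ and $B_{2r}(x)$. By \eqref{e:Phi} we get $[m]_r(x)\lesssim\Phi(x)/r$.

Let now $\zeta$ be a cutoff function which is supported in $P_2$ and equals $1$ on $P_3$, and let $\psi:=\zeta[\Phi^3]_r$. By \eqref{e:Phi} and H\"older's inequality, $\|\psi\|_{L^2}+\|\nabla\psi\|_{L^{6/5}}\lesssim\delta^3$. Using \eqref{e:dual} once more,
\[
r^3\int_{P_4}[m]_r^4\,dx\lesssim\int_{P_4}[m]_r\Phi^3dx\le\int m\psi\,dx
\lesssim\big(\|f\|_{L^2}+\|w\|_{L^6(P_2)}\big)\delta^3\lesssim\delta^4 .
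\]
Interpolation with the $L^1$ bound leads to
\begin{equation}\label{e:mp}
\|[m]_r\|_{L^p(P_4)}\lesssim\delta\,r^{1/p-1},\qquad1\le p\le4 .
\end{equation}
Since $|e(w_h)|\lesssim[m]_h$ and $\|w_h\|_{L^1(P_4)}\lesssim\delta$, Korn's inequality gives $\|\nabla w_h\|_{L^p(P_4)}\lesssim\delta h^{1/p-1}$ for $2\le p\le4$.

By the Sobolev--Poincar\'e inequality in $BD$ \cite{Temam}, for each $x\in P_4$ there is an affine map $a$ such that
\[
\Big(\fint_{B_{4h}(x)}|w-a|^{3/2}dy\Big)^{2/3}\lesssim h[m]_{4h}(x).
\]
In particular $|\nabla a-\nabla w_h(x)|\lesssim[m]_{4h}(x)$, so that $A_h\lesssim[m]_{4h}+|\nabla w_h|$. This proves (ii).

\medskip
\emph{Step 3. Constraints on the averaged strain.} We use the weak continuity of minors, as one does in the computation of polyconvex hulls (see \cite{Muller}). The entries of $\cof\nabla w$ and $\det\nabla w$ are divergences of fields bounded by $c|w-\bar w||\nabla w|$. Since $|\nabla w|^3\lesssim m$, H\"older's inequality gives
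\[
|(\cof\nabla w)*\kappa_h|+|(\det\nabla w)*\kappa_h|\lesssim A_h\,[\,|\nabla w|^3]_h^{1/3}\lesssim A_h^{4/3}\qquad\text{in }P_4 .
\]
We set
\[
M:=e(w_h),\qquad\theta_j:=\chi_j*\kappa_h,\qquad r_h:=f*\kappa_h+A_h^{4/3}.
\]
The function $A_h$ is bounded, hence $|M|+\theta_j+r_h\lesssim A_h$. By (ii) and \eqref{e:hyp},
\begin{equation}\label{e:Ar}
\int_{P_4}A_hr_h\,dx\lesssim\delta^2h^{-1/2}+\delta^{7/3}h^{-4/3}\lesssim\frac{\delta^2}h\max\{h,\delta/h\}^{1/3}.
\end{equation}

All wells have determinant $1$. Thus $\tr\nabla w+\tr\cof\nabla w+\det\nabla w=O(f)$, and
\begin{equation}\label{e:trace}
|\tr M|\lesssim r_h .
\end{equation}
Let $Y_j:=\frac12(\Id-V_j^{-2})$. The inequality $2\sym G\le\Id+G^TG$, applied to $G=\cof\nabla u$, shows that $\sym\cof\nabla u\le\Id-\sum_j\chi_jY_j+cf\,\Id$. Moreover,
\[
\cof\nabla u=\Id+(\tr\nabla w)\Id-\nabla w^T+\cof\nabla w .
\]
We convolve this and \eqref{e:strain} with $\kappa_h$ and use \eqref{e:trace}. In the sense of symmetric matrices we obtain
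\begin{equation}\label{e:two}
\theta_2Y_2+\theta_3Y_3-c\,r_h\Id\ \le\ M\ \le\ \theta_2X_2+\theta_3X_3+c\,r_h\Id .
\end{equation}
Explicitly,
\[
X_2=\tfrac12\diag(\lambda^{-2}-1,\lambda^2-1,0),\qquad Y_2=\tfrac12\diag(1-\lambda^2,1-\lambda^{-2},0),
\]
and $X_3$, $Y_3$ are obtained by exchanging the last two entries.

We claim that
\begin{equation}\label{e:cone}
\dist^2(M,\calC)\lesssim\theta_2\theta_3+A_hr_h\qquad\text{in }P_4.
\end{equation}
By symmetry it suffices to consider a point where $\theta_3\le\theta_2$. Let $r:=\theta_3+r_h$. By \eqref{e:two}, for a suitable $c$ the matrix $T:=\theta_2X_2+cr\Id-M$ is positive semidefinite, with $|T|\lesssim\theta_2+r$ and $T_{33}\lesssim r$. Therefore $|M_{33}|\lesssim r$ and
\[
M_{i3}^2=T_{i3}^2\le T_{ii}T_{33}\lesssim(\theta_2+r)r\qquad\text{for }i=1,2 .
\]
Let $M^0$ be the traceless part of the upper left $2\times2$ block of $M$, extended by zeros. By \eqref{e:trace} and $d_\pm\cdot X_2d_\pm=0$ we have
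\[
|M-M^0|^2\lesssim(\theta_2+r)r,\qquad d_\pm\cdot M^0d_\pm\le cr .
\]
Consider the linear map $N\mapsto(d_+\cdot Nd_+,\,d_-\cdot Nd_-)$ on the two-dimensional space of symmetric traceless $2\times2$ matrices. By \eqref{e:twins} it maps $b_+\odot n_+$ to $(0,\,d_-\cdot R_+V_2d_--1)$. The second component is negative, because $R_+V_2d_-$ is a unit vector different from $d_-$. In the same way $b_-\odot n_-$ is mapped to a negative multiple of $(1,0)$. Hence the map is an isomorphism, and the preimage of the negative quadrant is contained in $\calC$. It follows that $\dist(M^0,\calC)\lesssim r$. Since $(\theta_2+r)r\lesssim\theta_2\theta_3+A_hr_h$, the claim is proved.

\medskip
\emph{Step 4. The two minority variants rarely mix.} Let $M''$ and $G''$ be the lower right $2\times2$ blocks of $M$ and of $\nabla w_h$. We use the first inequality in \eqref{e:two} if $\lambda>1$, and the second one if $\lambda<1$. For one choice of the sign and some $c_0>0$,
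\[
\pm M''+c\,r_h\Id\ge c_0\diag(\theta_2,\theta_3).
\]
We take determinants and observe that $\det M''=\det\sym G''\le\det G''$. This gives
\[
c_0^2\,\theta_2\theta_3\le\det G''+cA_hr_h .
\]
The function $\det G''$ is the divergence of a field bounded by $c|w_h||\nabla w_h|$. We multiply by a cutoff function between $P_5$ and $P_4$ and integrate by parts:
\[
\int_{P_5}\theta_2\theta_3\,dx\lesssim\|w_h\|_{L^2(P_4)}\|\nabla w_h\|_{L^2(P_4)}+\int_{P_4}A_hr_h\,dx
\lesssim\delta^2h^{-1/2}+\int_{P_4}A_hr_h\,dx .
\]
Together with \eqref{e:cone} and \eqref{e:Ar} this proves (iii).
\end{proof}

\section{Approximation of deformations with small energy}\label{s:approx}

We first realize a constant strain in $\calC$ by a laminate (Section~\ref{s:lam}). We then relate $E_\eps$ to an energy with sharp interfaces (Section~\ref{s:rig}), and finally prove Theorem~\ref{t:cut}. By a \emph{phase function} we mean a function $\varphi$ with values in $\{1,2,3\}$ and finite total variation.

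\subsection{Lamination in a cube}\label{s:lam}

The next construction is the usual iterated lamination, truncated with the distance from the boundary (see \cite{Muller}). What matters here is that the error is small compared with the \emph{square} of the strain.

\begin{lemma}\label{l:lam}
Let $Q$ be a cube with side $\ell$, let $\tau\in(0,1]$, $M\in\calC$, and let $S$ be skew-symmetric. Set $A:=|M|+|S|$. Then there are $\psi\in W^{1,\infty}_0(Q;\R^3)$ and a phase function $\varphi$ on $\R^3$, with $\varphi=1$ outside $Q$, such that
\[
\fint_Q\dist^2(\Id+M+S+\nabla\psi,\SO V_\varphi)\,dx\lesssim\tau A^2+A^3,\qquad|D\varphi|(\R^3)\lesssim\tau^{-4}\ell^2 .
\]
\end{lemma}

\begin{proof}
By scaling we can take $\ell=1$. By Carath\'eodory's theorem, $M=\sum_jc_jb_j\odot n_j$ with $0\le c_j\lesssim A$. If some $c_j$ exceeds $1/2$, then $A\gtrsim1$ and we choose $\psi=0$, $\varphi=1$.

Otherwise we construct finite families $\mathcal Z_0:=\{Q\},\mathcal Z_1,\dots,\mathcal Z_4$, each consisting of disjoint open convex sets. If $c_j=0$ we set $\mathcal Z_j:=\mathcal Z_{j-1}$. If $c_j>0$, let $g$ be the continuous $\tau^j$-periodic function with $g(0)=0$, slope $1-c_j$ on $(0,c_j\tau^j)$ and slope $-c_j$ on $(c_j\tau^j,\tau^j)$. Then $0\le g\le c_j\tau^j$. For $Z\in\mathcal Z_{j-1}$ we define
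\[
\psi_Z(x):=b_j\min\big\{g(n_j\cdot x-t_Z),\ c_j\dist(x,\partial Z)\big\}\quad\text{for }x\in Z,
\]
and $\psi_Z:=0$ elsewhere. The function $g(n_j\cdot x-t_Z)$ is affine on a family of parallel slabs. By averaging we choose $t_Z$ so that the slabs with positive slope meet $Z$ in a set of volume at most $cc_j|Z|$, and the planes bounding the slabs meet $Z$ in a set of area at most $c\tau^{-j}|Z|$.

In each slab, the set of $x\in Z$ with $g(n_j\cdot x-t_Z)<c_j\dist(x,\partial Z)$ is convex, since the distance is concave on $Z$. We call these sets \emph{plates} if the slope is positive. The other ones, as $Z$ varies, form $\mathcal Z_j$. Up to a null set, the rest of $Z$ is contained in $\{\dist(\cdot,\partial Z)\le\tau^j\}$. Its volume is therefore at most $\tau^j\calH^2(\partial Z)$, and $|\nabla\psi_Z|\lesssim A$ there.

Surface area is monotone on convex sets. Hence the sets created inside $Z$ have total surface area at most $\calH^2(\partial Z)+c\tau^{-j}|Z|$. By induction, the sets in $\mathcal Z_j$ and the plates of step $j$ have total surface area at most $c\tau^{-j}$. In particular, the remainders of step $j$ have total volume at most $c\tau^j\tau^{1-j}=c\tau$.

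Let $\psi$ be the sum of all $\psi_Z$. On the plates of step $j$ we let $\varphi$ be the index of the well containing $\Id+b_j\otimes n_j$, and we set $\varphi:=1$ elsewhere. The bound on $|D\varphi|$ follows. It remains to consider $G:=M+S+\nabla\psi$.

On the plates of step $j$, which have volume $O(A)$, we have $G=b_j\otimes n_j+O(A)$. On the remainders, which have volume $O(\tau)$, we have $G=O(A)$. On the sets of $\mathcal Z_4$ the matrix $G=M+S-\sum_jc_jb_j\otimes n_j$ is skew-symmetric, so that
\[
\dist^2(\Id+G,\SO)\lesssim\min\{|G|^2,|G|^4\}\lesssim A^3 .
\]
Adding the three contributions concludes the proof.
\end{proof}

\subsection{Rigidity and regularization}\label{s:rig}

We recall two rigidity estimates. The first is due to Friesecke, James and M\"uller \cite{FJM}; for $p\neq2$ see \cite[Section 2.4]{CS}. If $B$ is a ball, $V$ is invertible, $1<p<\infty$ and $v\in W^{1,p}(B;\R^3)$, there is $F\in\SO V$ with
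\begin{equation}\label{e:FJM}
\|\nabla v-F\|_{L^p(B)}\le c(p,V)\|\dist(\nabla v,\SO V)\|_{L^p(B)} .
\end{equation}
The second is a special case of a theorem of Jerrard and Lorent.

\begin{theorem}[{\cite[Theorem 1]{JL}}]\label{t:JL}
Let $U\subset\R^3$ be bounded and open, and let $U'\subset\subset U$ be connected. There are $a,c>0$ such that if $u\in H^2(U;\R^3)$ and $\varsigma\in(0,1]$ obey
\[
\frac1\varsigma\int_U\big(\dist^2(\nabla u,K)+\varsigma^2|\nabla^2u|^2\big)dx\le a,
\]
then $\int_{U'}|\nabla u-F|^2dx\le c\,\varsigma^{1/2}$ for some $F\in K$.
\end{theorem}

Their hypothesis on the wells is that for each $i$ some vector $d$ satisfies $|U_id|>|U_jd|$ for all $j\ne i$. It holds with $d=e_i$ if $\alpha>\beta$, and with $d=\sum_{j\neq i}e_j$ if $\alpha<\beta$.

\begin{lemma}\label{l:phase}
Let $U\subset\R^3$ be bounded and open.
\begin{enumerate}
\item For $u\in H^2(U;\R^3)$ there is a phase function $\varphi$ such that $|D\varphi|(U)\lesssim E_\eps(u,U)$ and $\dist(\nabla u,\SO U_\varphi)\lesssim\dist(\nabla u,K)$. Moreover, $\dist(\nabla u,\SO U_1)\gtrsim1$ on $\{\varphi\ne1\}$.
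\item If $v\in H^1(U;\R^3)$, $\varphi$ is a phase function and $U'\subset U$ is an open set with $\dist(U',\partial U)\ge\eps$, then
\[
E_\eps(v*\kappa_\eps,U')\lesssim\frac1\eps\int_U\dist^2(\nabla v,\SO U_\varphi)\,dx+|D\varphi|(U).
\]
\end{enumerate}
The same holds for the wells $\tilde K$, with $V_j$ in place of $U_j$.
\end{lemma}

\begin{proof}
(i) Fix $\sigma>0$ such that the $2\sigma$-neighborhoods of the wells are disjoint. By Young's inequality, $\int_U\dist(\nabla u,K)|\nabla^2u|\,dx\lesssim E_\eps(u,U)$. By the coarea formula there are $\sigma_2,\sigma_3\in(\sigma/2,\sigma)$ such that the sets $\{\dist(\nabla u,\SO U_j)<\sigma_j\}$ have perimeter at most $cE_\eps(u,U)$ in $U$. We set $\varphi:=j$ on these two sets and $\varphi:=1$ elsewhere.

(ii) Let $x\in U'$, $B:=B_\eps(x)$, and let $i$ be the most frequent value of $\varphi$ in $B$. Then $|B\cap\{\varphi\ne i\}|\lesssim\eps|D\varphi|(B)$. By \eqref{e:FJM} there is $F\in\SO U_i$ with
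\[
\fint_B|\nabla v-F|^2dy\lesssim\fint_B\dist^2(\nabla v,\SO U_\varphi)\,dy+\eps^{-2}|D\varphi|(B).
\]
The left-hand side controls $|\nabla(v*\kappa_\eps)(x)-F|^2+\eps^2|\nabla^2(v*\kappa_\eps)(x)|^2$. It suffices to divide by $\eps$ and integrate in $x$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cut}}

\begin{proof}
We set $\delta:=(\eps\eta)^{1/2}$, so that $\eps\le\delta\le\eta$. The constant $\eta_0$ is reduced finitely many times in the argument.

\medskip
\emph{Step 1. Normalization.} We apply Theorem~\ref{t:JL} with $\varsigma:=2c_W\delta^2/a$, which is admissible for small $\eta_0$. On any prescribed connected set $U'\subset\subset\Sigma_{R'}$ we obtain $\|\nabla u-F\|^2_{L^2(U')}\lesssim\delta$ for some $F\in K$. After permuting the coordinates we may assume $F\in\SO U_1$.

We pass to the variables $\hat x:=tU_1x$ and $\hat u(\hat x):=tu(x)$, with $t:=|U_1^{-1}\nu|$. The wells become $\tilde K$, the height $x\cdot\nu$ becomes $\hat x\cdot\hat\nu$ for a unit vector $\hat\nu$, and energies change by bounded factors. We drop the hats, enlarge $R$, and choose $R'$ and $U'$ large enough. After a rotation of $u$ we may then assume that
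\[
E_\eps(u,P_0)\lesssim\eta,\qquad\|\nabla u-\Id\|^2_{L^2(P_1)}\lesssim\delta,
\]
where now $W=\dist^2(\cdot,\tilde K)$. It suffices to construct $v$ on $P_7$, since it can be extended by $u$ below and as an affine map above.

By Lipschitz truncation \cite[Proposition A.1]{FJM} there is $\bar u$ on $P_1$ with $\|\nabla\bar u\|_{L^\infty}\lesssim1$ and
\[
|\{\bar u\ne u\}|+\|\nabla\bar u-\nabla u\|^2_{L^2(P_1)}\lesssim\int_{P_1}\dist^2(\nabla u,\tilde K)\,dx\lesssim\delta^2 .
\]
By Poincar\'e's inequality, $\|\bar u-u\|_{H^1(P_1)}\lesssim\delta$. Let $w(x):=\bar u(x)-x$. Identity \eqref{e:strain} gives $\|e(w)\|_{L^1(P_1)}\lesssim\delta$. By Poincar\'e's inequality in $BD$ there are a skew-symmetric $S$ and $b\in\R^3$ with $\|w-Sx-b\|_{L^1(P_1)}\lesssim\delta$, and necessarily $|S|\lesssim\delta^{1/2}$.

We compose $u$ and $\bar u$ with the rigid motion $y\mapsto e^{-S}(y-b)$. Since $e^{-S}(\Id+S)=\Id+O(\delta)$, the new $w$ satisfies the assumptions of Theorem~\ref{t:strain}, with $L$ independent of $u$, $\eps$ and $\eta$. Finally, Lemma~\ref{l:phase}(i) provides a phase function $\varphi_0$ on $P_1$ with
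\begin{equation}\label{e:phi0}
\begin{gathered}
\frac1\eps\int_{P_1}\dist^2(\nabla\bar u,\SO V_{\varphi_0})\,dx+|D\varphi_0|(P_1)\lesssim\eta,\\
|\{\varphi_0\ne1\}|\lesssim\delta .
\end{gathered}
\end{equation}

\medskip
\emph{Step 2. The layers.} Let $h_k:=2^k\delta$ for $0\le k\le k_*$, where $h_{k_*}\in(h_*/2,h_*]$. We define
\[
\tau_k:=\max\{h_k,\delta/h_k\}^{1/50}\le1,\qquad t_k:=h_k/\tau_k .
\]
Then $t_0=\delta$, $t_{k_*}<1/200$, and
\begin{equation}\label{e:tau}
2^{49/50}\le\frac{t_{k+1}}{t_k}\le2^{51/50},\qquad\sum_{k=0}^{k_*}\tau_k\lesssim1 .
\end{equation}
We also set $t_{-1}:=0$ and $t_{k_*+1}:=2t_{k_*}$. For $s\in(1/3,1/2)$, to be chosen later, we consider the layers
\[
L_k:=\{x\in P_5:\ t_k<x\cdot\nu-s<t_{k+1}\},\qquad-1\le k\le k_* .
\]
For any $g\ge0$ independent of $s$, Fubini's theorem gives
\begin{equation}\label{e:avg}
\fint_{1/3}^{1/2}\int_{L_k}g\,dx\,ds\lesssim t_{k+1}\int_{P_5}g\,dx .
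\end{equation}

Let $w^{-1}:=w$, $w^k:=w_{h_k}$ for $0\le k\le k_*$, and $w^{k_*+1}:=0$. We define a Lipschitz map $z$ on $P_5$ by $z:=w$ below the layers, $z:=0$ above them, and
\[
z:=(1-\vartheta)w^k+\vartheta w^{k+1},\qquad\vartheta(x):=\frac{x\cdot\nu-s-t_k}{t_{k+1}-t_k},\qquad\text{in }L_k .
\]
In the first and in the last layer $z$ needs no correction. Indeed, $\|w-w_\delta\|_{L^2(P_5)}\lesssim\delta\|\nabla w\|_{L^2(P_1)}$ and $\|w^{k_*}\|_{H^1(P_5)}\lesssim\delta$, so that \eqref{e:avg} and \eqref{e:hyp} yield
\begin{equation}\label{e:ends}
\fint_{1/3}^{1/2}\int_{L_{-1}\cup L_{k_*}}|\nabla z|^2dx\,ds\lesssim\delta\|\nabla w\|_{L^2(P_1)}^2+\delta^2\lesssim\delta^2 .
\end{equation}

\medskip
\emph{Step 3. Filling the layers with laminates.} Fix $k$ with $0\le k<k_*$. We write $h:=h_{k+1}$, $A:=A_h$ and
\[
d:=\dist(e(w^k),\calC)+\dist(e(w^{k+1}),\calC).
\]
For $x\in P_5$, $y\in B_h(x)$ and $i\in\{k,k+1\}$, the definition of $A_h$ and Theorem~\ref{t:strain}(i) give
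\begin{equation}\label{e:local}
\begin{gathered}
|\nabla w^i(y)|+h|\nabla^2w^i(y)|+h^{-1}|w^{k+1}(y)-w^k(y)|\lesssim A(x),\\
|e(w^i)(y)|\lesssim[m]_{4h}(x).
\end{gathered}
\end{equation}

We tile the slab $\{t_k<x\cdot\nu-s<t_{k+1}\}$ with congruent cubes of side $\ell\in[\tau_kh_k/4,\tau_kh_k/2]$, and keep the cubes which meet $P_6$. They are contained in $L_k$. For such a cube $Q$, with center $x_Q$, let
\[
G_Q:=\big((1-\vartheta)\nabla w^k+\vartheta\nabla w^{k+1}\big)(x_Q).
\]
Let $S_Q$ be the skew-symmetric part of $G_Q$, and let $M_Q$ be the projection of $\sym G_Q$ onto $\calC$. We have $\ell/h\le\tau_k$ and $h|\nabla\vartheta|\lesssim\tau_k$. Thus \eqref{e:local} and the convexity of $\calC$ imply that, everywhere in $Q$,
\begin{equation}\label{e:freeze}
|\nabla z-M_Q-S_Q|\lesssim d+\tau_kA,\qquad|M_Q|+|S_Q|\lesssim A,\qquad|M_Q|\lesssim[m]_{4h}.
\end{equation}

We laminate only where the strain exceeds the threshold
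\[
\sigma_k:=\Lambda\,\delta\,h_k^{-1/4},\qquad\Lambda:=\eta^{-1/3}\geq1 .
\]
If $|M_Q|>\sigma_k$, we let $\psi_Q$, $\varphi_Q$ be given by Lemma~\ref{l:lam} applied to $M_Q$, $S_Q$ with $\tau=\tau_k^2$. Otherwise we set $\psi_Q:=0$ and $\varphi_Q:=1$, and note that $\dist^2(\Id+M_Q+S_Q,\SO)\lesssim\sigma_k^2+|S_Q|^3$. In both cases \eqref{e:freeze} gives
\begin{align}
\int_Q\dist^2(\Id+\nabla z+\nabla\psi_Q,\SO V_{\varphi_Q})\,dx&\lesssim\int_Q\big(d^2+\tau_k^2A^2+A^3+\sigma_k^2\big)dx,\label{e:elQ}\\
|D\varphi_Q|(\R^3)&\lesssim\frac1{\tau_k^9h_k\sigma_k}\int_Q[m]_{4h}\,dx .\label{e:perQ}
\end{align}
For \eqref{e:perQ} we used $\tau_k^{-8}\ell^2\lesssim\tau_k^{-9}h_k^{-1}|Q|$, and the fact that $[m]_{4h}\gtrsim\sigma_k$ on every laminated cube.

We sum over the cubes of $L_k$ and average in $s$ by means of \eqref{e:avg}. Recall that $\max\{h_k,\delta/h_k\}=\tau_k^{50}$. By Theorem~\ref{t:strain}(ii) and (iii), the contribution of \eqref{e:elQ} is at most a constant times
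\begin{equation}\label{e:elk}
\frac{h_k}{\tau_k}\Big(\frac{\delta^2}{h_k}\tau_k^{50/3}+\tau_k^2\frac{\delta^2}{h_k}+\frac{\delta^3}{h_k^2}+\frac{\Lambda^2\delta^2}{h_k^{1/2}}\Big)\lesssim\Lambda^2\delta^2\tau_k .
\end{equation}
By Theorem~\ref{t:strain}(i), the contribution of \eqref{e:perQ} is at most a constant times
\begin{equation}\label{e:perk}
\frac{h_k}{\tau_k}\,\frac{\delta}{\tau_k^9h_k\sigma_k}=\frac{h_k^{1/4}}{\Lambda\,\tau_k^{10}}\le\frac{\tau_k}\Lambda .
\end{equation}

\medskip
\emph{Step 4. Choice of the plane.} On $P_6$ we define
\[
\bar v(x):=x+z(x)+\sum_Q\psi_Q(x),
\]
where the sum runs over the cubes of all layers. We let $\varphi:=\varphi_0$ on $\{x\cdot\nu<s\}$, $\varphi:=\varphi_Q$ on each cube $Q$, and $\varphi:=1$ elsewhere. For almost every $s$, truncating $\varphi_0$ at the plane $\{x\cdot\nu=s\}$ increases its variation by at most
\[
2\calH^2(\{\varphi_0\ne1\}\cap\{x\cdot\nu=s\}).
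\]
By \eqref{e:phi0}, the average of this quantity in $s$ is $O(\delta)$.

We collect \eqref{e:phi0}, \eqref{e:ends}, \eqref{e:elk} and \eqref{e:perk}, and sum over $k$ using \eqref{e:tau}. This shows that for some $s\in(1/3,1/2)$
\[
\frac1\eps\int_{P_6}\dist^2(\nabla\bar v,\SO V_\varphi)\,dx+|D\varphi|(P_6)
\lesssim\eta+\delta+\frac{\Lambda^2\delta^2}\eps+\frac1\Lambda\lesssim\eta^{1/3}.
\]
By Lemma~\ref{l:phase}(ii), the map $y:=\bar v*\kappa_\eps$ obeys $E_\eps(y,P_7)\lesssim\eta^{1/3}$. It equals the identity on $\{x\cdot\nu>3/4\}$, and $\bar u*\kappa_\eps$ on $T:=P_7\cap\{x\cdot\nu<1/4\}$.

On $T$ we write $y-u=(\bar u-u)*\kappa_\eps+(u*\kappa_\eps-u)$. Since $\eps\|\nabla^2u\|_{L^2(P_0)}\lesssim\delta$ and $\eps\le\delta$,
\[
\|y-u\|_{H^1(T)}+\eps\|\nabla^2(y-u)\|_{L^2(T)}\lesssim\delta .
\]
Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,1/8]$ and $\zeta=1$ on $[1/4,\infty)$, and set
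\[
v:=u+\zeta(x\cdot\nu)(y-u).
\]
Then $E_\eps(v,T)\lesssim\eta+\delta^2/\eps\lesssim\eta$, and $v=y$ on $P_7\setminus T$. Undoing the normalization concludes the proof.
\end{proof}

\section{Sharp-interface limit}\label{s:gamma}

\subsection{Preliminaries}

The deformations with finite limiting energy are described by Kirchheim's theorem; see also the account in \cite{Muller}.

\begin{theorem}[\cite{Kirchheim}]\label{t:K}
Let $U\subset\R^3$ be open and let $u$ be locally Lipschitz with $\nabla u\in BV(U;K)$. Then $u$ is locally a simple laminate: every point has a neighborhood in which $\nabla u$ depends only on $x\cdot\nu$, for some $\nu\in\calN$.
\end{theorem}

A $BV$ laminate with gradient in $K$ has locally finitely many jumps. Hence $J_{\nabla u}$ is a locally finite union of pairwise disjoint \emph{interfaces}, and $u$ is locally affine away from them. Each interface is a connected component of the intersection of $U$ with a plane orthogonal to some $\nu\in\calN$. Near the interface, $u$ coincides with $u_\nu$ or with $x\mapsto-u_\nu(-x)$, up to a translation in $x$ and a rigid motion of the image.

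The energy $E_\eps$ is invariant under these operations and under $u\mapsto-u(-\,\cdot\,)$. It also has the scaling property
\begin{equation}\label{e:scale}
E_\eps\big(\rho^{-1}u(\rho\,\cdot),U\big)=\rho^{-2}E_{\rho\eps}(u,\rho U),\qquad\rho>0 .
\end{equation}

\subsection{Compactness and lower bound}

\begin{lemma}\label{l:lower}
Let $U\subset\R^3$ be bounded and open, $\eps_i\to0$ and $\sup_iE_{\eps_i}(u_i,U)<\infty$. Then a subsequence of $\nabla u_i$ converges in $L^2(U)$ to a field in $BV(U;K)$. If $u_i\to u$ in $L^1(U;\R^3)$, then
\begin{equation}\label{e:liminf}
E_0(u,U)\le\liminf_{i\to\infty}E_{\eps_i}(u_i,U).
\end{equation}
Moreover, $0<k(\nu)<\infty$ for all $\nu\in\calN$.
\end{lemma}

\begin{proof}
Let $\varphi_i$ be given by Lemma~\ref{l:phase}(i), and set $f_i:=\dist(\nabla u_i,K)$ and $h:=\eps_i^{1/4}$. Let $B:=B_{2h}(x)\subset U$, and let $j$ be the most frequent value of $\varphi_i$ in $B$. The relative isoperimetric inequality gives $|B\cap\{\varphi_i\ne j\}|^{2/3}\lesssim|D\varphi_i|(B)$. By \eqref{e:FJM} with $p=3/2$ there is $F_x\in K$ such that
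\[
\fint_B|\nabla u_i-F_x|\,dy\lesssim\Big(\fint_Bf_i^2dy\Big)^{1/2}+h^{-2}|D\varphi_i|(B).
\]
We integrate in $x$. For $U'\subset\subset U$ and large $i$, the fields $G_i:=\nabla u_i*\kappa_h$ satisfy
\[
\|\nabla u_i-G_i\|_{L^1(U')}+h\|\nabla G_i\|_{L^1(U')}\lesssim\|f_i\|_{L^2(U)}+hE_{\eps_i}(u_i,U),
\]
with a constant independent of $U'$. Since $\|f_i\|_{L^2}=O(h^2)$, the $G_i$ are bounded in $BV(U')$. Thus a subsequence of $\nabla u_i$ converges in $L^1_{\mathrm{loc}}$ to some $G\in BV(U;K)$. The convergence holds in $L^2(U)$ because $|\nabla u_i|\le c+f_i$.

The same estimate shows that $|DG|(U)\lesssim\liminf_iE_{\eps_i}(u_i,U)$ along this subsequence. In particular $k(\nu)>0$. Testing \eqref{e:k} with $u_\nu*\kappa_\eps$ shows that $k(\nu)<\infty$.

To prove \eqref{e:liminf}, fix compact subsets of finitely many interfaces of $u$. We cover them by the closures of the midsections of disjoint small cubes $x+\rho Q_\nu\subset U$, each of which meets only one interface. By \eqref{e:k} and \eqref{e:scale}, each cube contributes at least $k(\nu)\rho^2$ to the lower limit. Exhausting $J_{\nabla u}$ gives the assertion.
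\end{proof}

We record a consequence. Suppose that $u_i\to u_\nu$ in $L^1(Q_\nu;\R^3)$ and $\limsup_iE_{\eps_i}(u_i,Q_\nu)\le k(\nu)$. For every compact $C\subset Q_\nu$, applying \eqref{e:liminf} in $Q_\nu\setminus C$ yields
\begin{equation}\label{e:equi}
\limsup_{i\to\infty}E_{\eps_i}(u_i,C)\le k(\nu)\,\calH^2(C\cap\nu^\perp).
\end{equation}

\subsection{Optimal profiles}

Definition \eqref{e:k} only provides good maps along some sequence of values of $\eps$. As in \cite{CS}, we reach all values by restriction and rescaling. We halve the cube and recenter it at each step, so that the interface is not lost.

\begin{lemma}\label{l:all}
For every $\nu\in\calN$ there are maps $u_\eps\in H^2(Q_\nu;\R^3)$ such that $u_\eps\to u_\nu$ in $H^1$ and $E_\eps(u_\eps,Q_\nu)\to k(\nu)$ as $\eps\to0$.
\end{lemma}

\begin{proof}
We write $Q:=Q_\nu$ and $k:=k(\nu)$. We first show that there is $r_0>0$ with the following property. If $E_0(u,Q)\le k$ and $\|\nabla u-\nabla u_\nu\|_{L^2(Q)}\le r_0$, then
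\begin{equation}\label{e:single}
\nabla u=R\,\nabla u_\nu(\cdot-t\nu)\quad\text{for some }R\in\SO\text{ and }|t|<1/8 .
\end{equation}
The interfaces of $u$ are disjoint plane sections of $Q$. Planes orthogonal to two different twin normals form an angle of at least $\pi/3$. If both meet $B_{1/8}(0)$, they intersect inside $Q$. Hence in $B_{1/8}(0)$ the field $\nabla u$ depends only on $x\cdot\nu'$, for a single $\nu'\in\calN$.

For $\nu'\ne\nu$ such fields, including the constant ones, have positive distance from $\nabla u_\nu$ in $L^2(B_{1/8}(0))$. Therefore, if $r_0$ is small, $u$ has an interface $Q\cap\{x\cdot\nu=t\}$ with $|t|<1/8$. Its energy is $k$, so there is no other interface. For small $r_0$ the two variants are in the same order as for $u_\nu$, and \eqref{e:single} follows.

Let $\mathcal A(\eps,r,\gamma)$ be the set of $v\in H^2(Q;\R^3)$ with
\[
\|\nabla v-\nabla u_\nu\|_{L^2(Q)}\le r,\qquad E_\eps(v,Q)\le k+\gamma .
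\]
We claim that for each $r\in(0,r_0]$ there is $\gamma\in(0,r)$ such that
\begin{equation}\label{e:double}
\eps\le\gamma\ \text{ and }\ \mathcal A(\eps,r,\gamma)\ne\emptyset\quad\Longrightarrow\quad\mathcal A(2\eps,r,\gamma)\ne\emptyset .
\end{equation}
Otherwise there are $\eps_i\le\gamma_i\to0$ and $v_i\in\mathcal A(\eps_i,r,\gamma_i)$ with $\mathcal A(2\eps_i,r,\gamma_i)=\emptyset$. By Lemma~\ref{l:lower}, a subsequence of $\nabla v_i$ converges in $L^2$ to a field as in \eqref{e:single}.

The cube $Q$ contains four disjoint translates of $\frac12Q$ centered on the plane $\{x\cdot\nu=t\}$. On one of them, with center $x_i$, the energy of $v_i$ is at most $(k+\gamma_i)/4$. By \eqref{e:scale}, the map $x\mapsto2R^Tv_i(x_i+x/2)$ belongs to $\mathcal A(2\eps_i,r,\gamma_i)$ for large $i$. This contradiction proves \eqref{e:double}.

By \eqref{e:k} and Lemma~\ref{l:lower}, the set $\mathcal A(\eps,r,\gamma)$ is nonempty for arbitrarily small $\eps$. Iterating \eqref{e:double}, for every $\eps\le\gamma$ we find $\eps'\in(\eps/2,\eps]$ with $\mathcal A(\eps',r,\gamma)\ne\emptyset$.

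Now let $\eps_i\to0$ be arbitrary. Letting $r\to0$ slowly, we obtain $\rho_i\in(1/2,1]$ and $v_i\to u_\nu$ in $H^1(Q;\R^3)$ with $\limsup_iE_{\rho_i\eps_i}(v_i,Q)\le k$. Along a subsequence $\rho_i\to\rho$, and \eqref{e:equi} gives
\[
\limsup_{i\to\infty}E_{\rho_i\eps_i}(v_i,\rho_iQ)\le k\rho^2 .
\]
By \eqref{e:scale}, the maps $u_i:=\rho_i^{-1}v_i(\rho_i\,\cdot)$ obey $\limsup_iE_{\eps_i}(u_i,Q)\le k$, and they converge to $u_\nu$ in $H^1$. Since the sequence $\eps_i$ was arbitrary,
\[
\inf_v\big\{\|v-u_\nu\|_{H^1(Q)}+|E_\eps(v,Q)-k|\big\}\to0\qquad\text{as }\eps\to0,
\]
which is the assertion.
\end{proof}

\begin{lemma}\label{l:profile}
Let $\nu\in\calN$, $R,h>0$, and $Z:=\{x:|x\cdot\nu|<3h,\ |x-(x\cdot\nu)\nu|<R\}$. For small $\eps$ there are $p_\eps\in H^2(Z;\R^3)$ such that
\begin{enumerate}
\item $p_\eps\to u_\nu$ in $H^1(Z;\R^3)$;
\item $p_\eps$ is affine, with gradient in $K$, on each of the sets $\{\pm x\cdot\nu>2h\}$;
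\item $\limsup_{\eps\to0}E_\eps(p_\eps,Z\cap C)\le k(\nu)\,\calH^2(C\cap\nu^\perp)$ for every compact $C\subset\R^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We rescale the maps of Lemma~\ref{l:all} to a sufficiently large cube. By \eqref{e:equi}, their energy tends to zero on compact sets which do not meet $\nu^\perp$. After a dilation and a translation we can therefore apply Theorem~\ref{t:cut} in the two slabs $\{h<\pm x\cdot\nu<2h\}$, with normals $\pm\nu$ and with $\eta\to0$. We extend the resulting maps affinely, and keep the original ones for $|x\cdot\nu|\le h$. This gives (ii) and (iii).

In the two slabs the energy of $p_\eps$ tends to zero. By Lemma~\ref{l:lower}, every subsequence has a further subsequence converging in $H^1$ to a map which is affine in each slab. This map agrees with $u_\nu$ on an open subset of each slab, hence everywhere, and (i) follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

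\begin{proof}
The bounds on $k$, compactness and the lower bound follow from Lemma~\ref{l:lower} and Poincar\'e's inequality. It remains to prove the upper bound for a map $u$ with $E_0(u,\Omega)<\infty$.

For $\rho>1$ the map $u^\rho:=\rho u(\cdot/\rho)$ is defined on $\Omega':=\rho\,\Omega$, which contains $\overline\Omega$. Moreover, $E_0(u^\rho,\Omega')=\rho^2E_0(u,\Omega)$, and $u^\rho\to u$ in $L^1(\Omega;\R^3)$ as $\rho\to1$. The $\Gamma$-upper limit is lower semicontinuous. Hence it suffices to consider a map $u$ defined on $\Omega'$, and to find $u_\eps\to u$ in $L^1(\Omega;\R^3)$ with
\begin{equation}\label{e:limsup}
\limsup_{\eps\to0}E_\eps(u_\eps,\Omega)\le E_0(u,\Omega').
\end{equation}

Only finitely many interfaces $\Gamma_1,\dots,\Gamma_N$ of $u$ in $\Omega'$ meet $\overline\Omega$. Let $\nu_j\in\calN$ be their normals. We choose relatively open sets $\omega_j\subset\subset\Gamma_j$ containing $\Gamma_j\cap\overline\Omega$, and set
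\[
Z_j:=\{x+t\nu_j:\ x\in\omega_j,\ |t|<3h\}.
\]
For small $h$ these cylinders have disjoint closures contained in $\Omega'$. Furthermore, $\overline Z_j$ meets no interface other than $\Gamma_j$, and its lateral boundary does not meet $\overline\Omega$.

Since $\Omega'$ is simply connected, $\Gamma_j$ separates it into two components $\Omega_j^\pm$, which contain the upper and the lower half of $Z_j$, respectively. For $i\ne j$, the set $\Gamma_i\cup Z_i$ is connected and does not meet $\Gamma_j$. It is therefore contained in one of these two components.

We modify $u$ on $\Omega$ successively for $j=1,\dots,N$. Before step $j$, the current map coincides in $Z_j\cap\Omega$ with $u_{\nu_j}$ or with $-u_{\nu_j}(-\,\cdot\,)$, up to a translation in $x$ and a rigid motion. We replace it there by the corresponding profile $p_\eps$ or $-p_\eps(-\,\cdot\,)$ of Lemma~\ref{l:profile}, with $R$ large. We compose this profile with a rigid motion, so that it agrees with the current map near the lower base of $Z_j$. On $(\Omega\cap\Omega_j^+)\setminus Z_j$ we compose the current map with the rigid motion which produces agreement near the upper base.

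Both rigid motions exist by Lemma~\ref{l:profile}(i) and (ii), and the corrections they introduce tend to zero with $\eps$. After $N$ steps we obtain $u_\eps\in H^2(\Omega;\R^3)$ with $u_\eps\to u$ in $H^1(\Omega;\R^3)$. Outside the cylinders, $u_\eps$ is locally affine with gradient in $K$. By frame indifference and Lemma~\ref{l:profile}(iii),
\[
\limsup_{\eps\to0}E_\eps(u_\eps,\Omega)\le\sum_{j=1}^Nk(\nu_j)\,\calH^2(\overline\omega_j)\le E_0(u,\Omega').
\]
This is \eqref{e:limsup}.
\end{proof}

\begin{remark}
Theorem~\ref{t:K} is used only in Section~\ref{s:gamma}, to describe the limiting deformations. Theorems~\ref{t:cut} and \ref{t:strain} do not depend on it, and they hold for planes of any orientation.
\end{remark}

\begin{remark}
The model contains the three martensitic variants but no well for the austenite. Such a well is not covered by our argument. Indeed, no direction is strictly shortened by all three variants relative to an austenite of the same volume, so that \eqref{e:dual} is not available.
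\end{remark}

\end{document}
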